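# Sharp Brownian approximations for monotone functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** With three finite moments, a random walk of length $n$ can in general be coupled with Brownian motion only to within a distance of about $n^{1/3}$. This paper shows that if the error is measured on one side only, its mean can be reduced to $O(\log n)$, and to a constant for symmetric increments. The exact order is found for every distribution with finite variance. The same argument gives a Berry–Esseen theorem for all increasing events determined by the path after time $n$, including a version for martingales in several dimensions.

## 1. Introduction and main results

Consider a random walk $S_k=X_1+\cdots+X_k$, $k\ge0$, whose increments are independent copies of a variable $X$ with $EX=0$ and $EX^2=1$. Write $S(t)$, $t\ge0$, for its linear interpolation, and $W$ for a standard Wiener process. When $f$ is a functional of the path on a long interval $[0,n]$, Donsker's theorem suggests $Ef(W)$ as an approximation for $Ef(S)$. What is known about the error depends strongly on $f$.

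For boundary crossing problems the error is small. Suppose that $E|X|^3<\infty$. Nagaev [12] and Sakhanenko [13] show that the chance of staying between two boundaries, Lipschitz on the Brownian scale, is then approximated to order $1/\sqrt n$. Correction terms of this order are given by Siegmund [14], Siegmund and Yuh [15] and Denisov, Tarasov and Wachtel [5] for linear boundaries. Keener [7] derives them for smooth functions of the time and place at which a smooth curve is crossed.

For general functionals the rates are much slower. With three moments, the Prokhorov distance between the rescaled processes is $O(n^{-1/8})$ (Borovkov [3]), and $\sup_{t\le n}|S(t)-W(t)|$ can be made $o(n^{1/3})$ (Komlós, Major and Tusnády [8], Major [11]). Neither exponent can be improved, because $W$ cannot follow the largest jump of the walk. With exponential moments the coupling error is $O(\log n)$, and it can be $o(\log n)$ almost surely only if $X$ is normal (Bártfai [1]). The recent high-dimensional theorems of Chernozhukov, Chetverikov, Kato and Koike [4] and Lopes and Masini [10] cover events that are rectangles in the coordinates $S_k$. Up to logarithms, they give the rate $n^{-1/2}$ for light tails, and [4] gives $n^{1/p-1/2}$ with $p$ moments.

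It will be shown here that monotonicity alone gives the boundary crossing rate, apart from a logarithm caused by skewness. Order paths pointwise, and call $f$ *increasing* if $x\le y$ implies $f(x)\le f(y)$. An event is increasing if its indicator is. Examples include reaching an upper boundary before a lower one, spending a given amount of time above a curve, having a run of a given length above it, and having a large average. Arbitrary unions and intersections of increasing events are increasing.

The distribution of $X$ enters through
$$
q(t)=E\exp(\mathrm itX)-1+\frac{t^2}2,\qquad \gamma_n=\int_{1/\sqrt n}^\infty\frac{|q(t)|}{t^4}\,dt,\qquad 1\le n\le\infty .
$$
The usual Taylor bounds for characteristic functions show that $\gamma_n=o(\sqrt n)$. When $E|X|^3<\infty$, they give
$$
\gamma_n\le1+\frac{E|X|^3}{12}\log n,\qquad \frac{\gamma_n}{\log n}\to\frac{|EX^3|}{12}.\tag{1.1}
$$
If $X$ is symmetric, then $q\ge0$, and $\gamma_\infty=\pi E|X|^3/12$ by Fubini's theorem. The functional enters only through its sensitivity to constant shifts of the Brownian path,
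$$
Q_f(h)=\sup_{x\in\mathbb R}E[f(W+x+h)-f(W+x)].
$$

**Theorem 1.1.** *There is an absolute constant $C$ such that*
$$
|Ef(S)-Ef(W)|\le C\,Q_f(\gamma_n)
$$
*for all $n\ge1$ and every increasing Borel functional $f$ on $\mathcal C[0,n]$ with $E|f(W)|$ and $Q_f(\gamma_n)$ finite.*

No continuity is required of $f$, and $X$ may be lattice. The bound is the one that would follow if $S$ could be kept within a constant multiple of $\gamma_n$ of $W$. Although that is impossible in general, a one-sided version is true. Define
$$
\Delta_n=\inf E\sup_{0\le t\le n}[S(t)-W(t)],
$$
where the infimum is over all couplings of $S$ and $W$.

**Theorem 1.2.** *There are absolute constants $0<c<C<\infty$ such that*
$$
c\gamma_n\le\Delta_n\le C\gamma_n,\qquad 1\le n\le\infty .
$$

Thus three moments suffice for a one-sided error of order $\log n$, and this order is exact whenever $EX^3\ne0$. For symmetric increments there is a coupling with
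$$
E\sup_{t\ge0}[S(t)-W(t)]\le C\,E|X|^3,
$$
and no coupling makes the left side finite if $E|X|^3=\infty$. Applying the theorem to $-S$ as well places the walk between two Brownian motions, up to errors of this size.

The Berry–Esseen theorem concerns increasing events determined by $S_n$. The next result extends it to increasing events determined by the whole path from time $n$ on.

**Theorem 1.3.** *Assume:*

1. *$\mathbb R^d$ is ordered by a closed convex cone $K$ with nonempty interior, so that $x\le y$ means $y-x\in K$.*
2. *$X_k$, $k\ge1$, are martingale differences in $\mathbb R^d$, with conditional covariance the identity and $E[|X_k|^3\mid\mathcal F_{k-1}]\le\beta$.*

*Let $W$ be standard Brownian motion in $\mathbb R^d$. Then, for all $n\ge1$ and every increasing Borel set $A\subset\mathcal C([n,\infty),\mathbb R^d)$,*
$$
|P(S\in A)-P(W\in A)|\le\frac{C\beta\log(n+1)}{\sqrt n},\tag{1.2}
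$$
*where $C$ depends only on $d$ and $K$. For i.i.d. real increments with the usual order, the logarithm can be omitted if $X$ is symmetric. If instead $EX^3\ne0$, the supremum over $A$ of the left side has exact order $\log n/\sqrt n$.*

The bound passes to differences of increasing events, such as staying between two boundaries. For a real martingale and the single variable $S_n$, the rate in (1.2) is due to Bolthausen [2] and El Machkouri and Ouchti [6].

For skewed increments the logarithm can be removed by the classical device of matching third moments. Let $\kappa=EX^3$, let $\Pi$ be a Poisson process with rate $1/(8\kappa^2)$, independent of $W$, and let $L$ be the linear interpolation of
$$
L(k)=\frac{W(k)}{\sqrt2}+2\kappa[\Pi(k)-E\Pi(k)],\qquad k=0,1,\ldots.
$$
If $\kappa=0$, take $L(k)=W(k)$.

**Theorem 1.4.** *There is an absolute constant $C$ such that, for i.i.d. real increments with $EX^4<\infty$ and every increasing Borel set $A\subset\mathcal C[n,\infty)$,*
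$$
|P(S\in A)-P(L\in A)|\le C\sqrt{EX^4/n}.
$$

These theorems give orders of magnitude, and do not identify the coefficient of a correction term for a particular $f$. For Lipschitz boundaries and skewed real increments, the Nagaev–Sakhanenko bound remains better than (1.2) by a logarithm.

The upper bounds start from a telescoping sum, as in Lindeberg [9] and Keener [7]. If $V_k$ is the conditional expectation of $f$ when the increments after time $k$ are replaced by normal ones, the error is $\sum_kE(V_{k+1}-V_k)$. In [7] this sum is controlled by a bound, going back to Hogan, for the number of visits near the boundary. Here there is no boundary. Instead, the normal continuation is perturbed by a signed mixture of step functions, with height of order $r$ and delay of order $r^2$, $r=1,2,4,\ldots$. Advancing $k$ postpones each step, and by monotonicity this changes $V_k$ in a known direction. Section 2 shows that this gain exceeds the replacement error, so the perturbed $V_k$ form a supermartingale. The upper bounds are deduced in Section 3, and the lower bounds are proved in Section 4.

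## 2. A bound for $Ef(Y_1,\ldots,Y_N)$

Let $K$ be a cone as in Theorem 1.3. Fix $\mathbf e\in K$, with $|\mathbf e|\ge1$, such that $-|x|\mathbf e\le x\le|x|\mathbf e$ for all $x$. On the real line take $\mathbf e=1$. Constants $c,C$ may change from line to line, and depend only on $d$ and $\mathbf e$ unless otherwise indicated. **Sums over $r$ or $s$ run over $1,2,4,\ldots$.**

Let $Z=\xi+J$, where $\xi$ is standard normal in $\mathbb R^d$ and $J$ is independent of $\xi$ with $E|J|^2\le d$. Except in the proof of Theorem 1.4, $J$ will be zero. Let $G_k=\sum_{i=1}^k(\xi_i+J_i)$, $k\ge0$, be the walk formed from independent copies of $(\xi,J)$.

Call a function $\delta\ge0$ on $(0,\infty)$ *regular* if $r^2\delta(r)$ is nonincreasing and $r^4\delta(r)$ is nondecreasing. Fix a regular $\delta$ and an integer $N\ge1$. Let $g$ be a bounded increasing Borel function of sequences $h=(h_0,h_1,\ldots)$ in $\mathbb R^d$ that depends only on $h_0,\ldots,h_{N-1}$, and define
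$$
u(h)=Eg(G+h).
$$
Vectors are identified with constant sequences.

For $r\ge1$, call $(h,h')$ an *$r$-pair* if all terms of $h$ and $h'$ have length at most $r$, and both sequences equal the same constant on $\{k\ge r^2\}$. Define
$$
\omega(r)=\sup_{r\text{-pairs}}E|g(G+h)-g(G+h')|,\qquad
\bar\omega(r)=\sum_{j\ge0}2^{-5j}\omega(2^jr),\qquad
\Sigma=\sum_r\delta(r)\omega(r).
$$
Then $\omega$ is nondecreasing and $\Sigma<\infty$. From the definitions and the bound $\delta(r)\le2^{4j}\delta(2^jr)$,
$$
\omega(Br)\le\bar\omega(Br)\le(2B)^5\bar\omega(r)\quad(B\ge1),\qquad \sum_r\delta(r)\bar\omega(r)\le2\Sigma.\tag{2.1}
$$
In particular, constant factors in the argument of $\bar\omega$ can be ignored.

For an eventually constant sequence $a$ with $a_0=0$, put
$$
\|a\|^2=\sum_{k\ge1}|a_k-a_{k-1}|^2,\qquad \langle a\rangle=\sum_{k\ge1}(a_k-a_{k-1})\cdot\xi_k .
$$
Shifting the means of the $\xi_k$ gives the Cameron–Martin formula,
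$$
EH(G+a)=E\big[H(G)\exp(\langle a\rangle-\|a\|^2/2)\big],\tag{2.2}
$$
for bounded Borel $H$. So $u$ has derivatives $\partial_a$ of all orders in these directions.

**Lemma 2.1.** *Let $r$ be a positive integer, let $(h,h')$ be an $r$-pair, and put $H(y)=|g(y+h)-g(y+h')|$. Let $a,a^1,\ldots,a^j$, with $j\le4$, vanish at $k=0$ and be constant on $\{k\ge r^2\}$.*

*(a) If $\|a\|\le B$ and $\theta>0$, then $EH(G+a)\le C_{\theta,B}EH(G)+\theta\bar\omega(r)$.*

*(b) $|\partial_{a^1}\cdots\partial_{a^j}u(h)-\partial_{a^1}\cdots\partial_{a^j}u(h')|\le C\bar\omega(r)\prod_i\|a^i\|$.*

*(c) If $j\ge1$ and $a^1$ vanishes on $\{k\ge r^2\}$, then $|\partial_{a^1}\cdots\partial_{a^j}u(h)|\le C\bar\omega(r)\prod_i\|a^i\|$.*

*Proof.* Suppose first that $\|a\|=1$. Then $|a_k|\le r$, so $(h+za,h'+za)$ is a $(1+|z|)r$-pair for real $z$. If $|x-z|\le1/2$, then
$$
\exp(x^2/4)\le C\exp(-z^2/8)\exp(zx-z^2/2).
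$$
Summing over integers $z$ and using (2.2) and (2.1),
$$
E\big[H(G)\exp(\langle a\rangle^2/4)\big]\le C\sum_{z\in\mathbb Z}\exp(-z^2/8)\,\omega((1+|z|)r)\le C\bar\omega(r).\tag{2.3}
$$
Part (a) follows from (2.2) and (2.3), since $\exp(B|x|)\le C_{\theta',B}+\theta'\exp(x^2/4)$ for every $\theta'>0$.

For (b) and (c), we can assume that every $\|a^i\|=1$. Differentiating (2.2), the difference in (b) is the expectation of $g(G+h)-g(G+h')$ times a polynomial in the $\langle a^i\rangle$ of degree $j$ with bounded coefficients. For $j\ge1$, this polynomial is bounded by $C\sum_i\exp(\langle a^i\rangle^2/4)$, and (2.3) applies. The case $j=0$ is immediate.

For (c), let $\phi(t)=\partial_{a^2}\cdots\partial_{a^j}u(h+ta^1)$. For $0\le t\le1$, $(h+ta^1,h)$ is a $2r$-pair. By (b), both $|\phi(1)-\phi(0)|$ and $|\phi'(t)-\phi'(0)|$ are at most $C\bar\omega(r)$. The mean value theorem then gives $|\phi'(0)|\le C\bar\omega(r)$. ∎

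To define the perturbations, let $\lambda=1/(8|\mathbf e|)$. Let $\eta$ be independent of all other variables, with a fixed smooth density supported in $\{|x-\lambda\mathbf e|\le\lambda/2\}$. Then
$$
\lambda\mathbf e/2\le\eta\le\mathbf e/4,\qquad|\eta|\le1/2 .
$$
Define steps and ramps by
$$
p^{r,t}_k=2r\mathbf e\,I\{k\ge t\},\qquad\chi^r_k=\min\{k/r^2,1\},
$$
and note that $\|x\chi^r\|=|x|/r$. The gains from postponing a step are measured by
$$
\begin{aligned}
U^+(r)&=E\big[u(Z+r\eta+p^{r,0})-u(Z+r\eta+p^{r,r^2})\big],\\
U^-(r)&=E\big[u(Z-r\eta-p^{r,r^2})-u(Z-r\eta-p^{r,0})\big].
\end{aligned}
$$
Both integrands are nonnegative, because $u$ is increasing. The next lemma shows that these gains control all local changes of the path.

**Lemma 2.2.** $\displaystyle\Sigma\le C\sum_r\delta(r)[U^+(r)+U^-(r)]$.

*Proof.* Let $b^r=r\mathbf e(1-\chi^r)$ for $r=1,2,4,\ldots$, let $b^{1/2}=0$, and put $\Omega(r)=u(b^r)-u(-b^r)$.

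Take an $r$-pair $(h,h')$ with final value $z$, and let $a=z\chi^r$, so that $\|a\|\le1$. The sequences $h-a$ and $h'-a$ are bounded by $2r$ and vanish on $\{k\ge r^2\}$, so they lie between $-b^{4r}$ and $b^{4r}$. Thus
$$
|g(G+h)-g(G+h')|\le g(G+a+b^{4r})-g(G+a-b^{4r}).
$$
By Lemma 2.1(a) and (2.1), $\omega(r)\le C\Omega(4r)+\bar\omega(r)/4$. Multiply by $\delta(r)$ and sum. The last term contributes at most $\Sigma/2$. Since $\delta(r)\le4^4\delta(4r)$ and $\sum_{s\ge r}\delta(s)\le2\delta(r)$, it follows that
$$
\Sigma\le C\sum_r\delta(r)\Omega(r)\le C\sum_r\delta(r)[\Omega(r)-\Omega(r/2)].\tag{2.4}
$$

Next, the event $\{|Z+\mathbf e/2|\le1/4\}$ has probability at least $c$, because $P(|J|^2\le2d)\ge1/2$. On this event, $y=Z+r\eta$ satisfies
$$
|y|\le Cr,\qquad-3\mathbf e/4\le y\le(r-1)\mathbf e/4 .
$$
For such $y$, let $a=-(y+2r\mathbf e)\chi^r$, so that $\|a\|\le C$, and put
$$
h=y+p^{r,0}+a=(y+2r\mathbf e)(1-\chi^r),\qquad h'=y+p^{r,r^2}+a .
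$$
Then $h\ge b^r$. Also $h'\le b^{r/2}$, for $h'$ vanishes on $\{k\ge r^2\}$, and when $k<r^2$,
$$
h'_k=h_k-2r\mathbf e\le\Big(\frac{r-1}4-\frac{2k}r\Big)\mathbf e\le b^{r/2}_k .
$$
So, by Lemma 2.1(a), for any $\theta>0$,
$$
u(b^r)-u(b^{r/2})\le u(h)-u(h')\le C_\theta\big[u(y+p^{r,0})-u(y+p^{r,r^2})\big]+\theta\bar\omega(r).
$$
Averaging over the event bounds the left side by $C_\theta U^+(r)+\theta\bar\omega(r)$. The same argument with signs reversed applies to $u(-b^{r/2})-u(-b^r)$. Hence
$$
\Omega(r)-\Omega(r/2)\le C_\theta[U^+(r)+U^-(r)]+2\theta\bar\omega(r).
$$
Insert this in (2.4). If $\theta$ is small enough, the last term again contributes at most $\Sigma/2$. ∎

We turn to the error from replacing one increment. Let $\mathcal S_r$ be the class of bounded $C^4$ functions $\phi$ on $\mathbb R^d$ with $|\nabla^j\phi|\le r^{-j}$ for $j=2,3,4$. For the rest of this section, $(X,D)$ is a pair of random vectors. Here $X$ is an increment, and $D$ is a displacement affecting a single position. The pair is assumed to satisfy the following conditions for $r=1,2,4,\ldots$:

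- **(A1)** $|E\phi(X)-E\phi(Z)|\le\delta(r)$ for $\phi\in\mathcal S_r$.
- **(A2)** The same bound holds if $\phi\in\mathcal S_1$, $|\phi|\le1$ and $\phi$ vanishes on $\{|x|\le r/2\}$.
- **(A3)** $P(D\ne0,\ 1+|X|+|D|\ge r)\le\delta(r)$.

Let $\iota=(1,0,0,\ldots)$.

**Lemma 2.3.** *Let $s\in\{1,2,4,\ldots\}$, and let $p=0$ or $p=p^{s,t}$ with $t\le s^2$. Then*
$$
\begin{aligned}
Eu\big(X+s\eta+p+(D-s\eta)\iota\big)&\le Eu(Z+s\eta+p)+C\Sigma,\\
Eu\big(X-s\eta-p+(D+s\eta)\iota\big)&\ge Eu(Z-s\eta-p)-C\Sigma .
\end{aligned}
$$

*Proof.* The second inequality is the first for $-g(-\,\cdot)$, $-X$, $-D$ and $-Z$, so only the first needs proof.

If $|D|\le\lambda s/2$, then $D\le s\eta$, and deleting the term $(D-s\eta)\iota$ can only increase $u$. Otherwise $s\le C|D|$, and the sequences with and without this term form a $C(1+|X|+|D|)$-pair. By (A3) and (2.1), the deletion therefore costs at most $\sum_r\delta(r)\omega(Cr)\le C\Sigma$. With $\psi(y)=u(y+p)$, it remains to show that
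$$
|E\psi(X+s\eta)-E\psi(Z+s\eta)|\le C\Sigma.\tag{2.5}
$$

For $r\ge s$, put $\psi_r(y)=u(y\chi^r+p)$. Fix a smooth $\zeta$ with values in $[0,1]$, equal to one on $\{|y|\le1\}$ and zero on $\{|y|\ge2\}$, and let $\zeta_r(y)=\zeta(y/r)$. By (2.2), $\psi_r(y)\to u(p)$ as $r\to\infty$. Telescoping $\zeta_r(\psi-\psi_r)$ gives
$$
\psi-u(p)=\zeta_s(\psi-\psi_s)+\sum_{r\ge s}\big[\zeta_r(\psi_r-\psi_{2r})+(\zeta_{2r}-\zeta_r)(\psi-\psi_{2r})\big],\tag{2.6}
$$
with uniformly bounded partial sums.

Let $r\ge s$ and $|y|\le2r$. Then $(y+p,\,y\chi^r+p)$ is a $Cr$-pair, so
$$
|\psi(y)-\psi_r(y)|\le C\bar\omega(r).
$$
Also,
$$
|\nabla^j(\psi_r-\psi_{2r})(y)|\le C\bar\omega(r)r^{-j},\qquad0\le j\le4 .
$$
To see this, note that the derivative of $\psi_r$ in unit directions $x^1,\ldots,x^j$ is
$$
\partial_{x^1\chi^r}\cdots\partial_{x^j\chi^r}u(y\chi^r+p).
$$
Since $\chi^r-\chi^{2r}$ vanishes on $\{k\ge4r^2\}$, Lemma 2.1(c) allows each direction $x^i\chi^r$ to be changed to $x^i\chi^{2r}$. Lemma 2.1(b) then allows the base point to be changed to $y\chi^{2r}+p$. All directions have norm at most $C/r$, so each change costs at most $C\bar\omega(r)r^{-j}$.

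Now replace each function $\phi$ on the right side of (2.6) by $x\mapsto E\phi(x+s\eta)$. Because $\eta$ has a smooth density, the first becomes $C\bar\omega(s)$ times a member of $\mathcal S_s$. The term $\zeta_r(\psi_r-\psi_{2r})$ becomes $C\bar\omega(r)$ times a member of $\mathcal S_r$. The term $(\zeta_{2r}-\zeta_r)(\psi-\psi_{2r})$ vanishes on $\{|y|\le r\}$, and $|s\eta|\le r/2$, so it becomes $C\bar\omega(r)$ times a function as in (A2). The left side of (2.5) is thus at most $C\sum_r\delta(r)\bar\omega(r)\le C\Sigma$. ∎

**Theorem 2.4.** *There is a constant $C_1$ with the following property. Let $(X_k,D_k)$, $1\le k\le N$, be adapted, with conditional distributions given $\mathcal F_{k-1}$ satisfying (A1)–(A3). Put*
$$
Y_k=X_1+\cdots+X_k+D_k,\qquad w_s=C_1\min\{s^2,N\}\delta(s),
$$
*and assume $\sum_sw_s\le1$. Let $f$ be a bounded increasing Borel function on $(\mathbb R^d)^N$, and let $v(x)=Ef(G_1+x\mathbf e,\ldots,G_N+x\mathbf e)$. Then*
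$$
v(-1)-\mathcal E\le Ef(Y_1,\ldots,Y_N)\le v(1)+\mathcal E,\qquad\mathcal E=\sum_sw_s[v(3s)-v(-3s)].
$$

*Proof.* Let $m_s=\min\{s^2,N\}$, and for $g$ and $u$ as above define
$$
\Lambda g=Eu(Z+\eta)+\sum_s\frac{w_s}{m_s}\sum_{t=0}^{m_s-1}E\big[u(Z+s\eta+p^{s,t})-u(Z-s\eta-p^{s,t})\big].
$$
This is the integral of $g$ against a finite signed measure with total mass one. For a pair $(X,D)$ satisfying (A1)–(A3), let
$$
g^*(y_0,y_1,\ldots)=Eg(X+D,X+y_0,X+y_1,\ldots).
$$
The sequence $(0,Z+G_0,Z+G_1,\ldots)$ has the same distribution as $G$, and so
$$
Eg^*\big(G+Z\pm(s\eta+p^{s,t})\big)=Eu\big(X\pm(s\eta+p^{s,t+1})+(D\mp s\eta)\iota\big).
$$
The same identity holds with the steps omitted.

Apply Lemma 2.3 to each term of $\Lambda g^*$ and subtract $\Lambda g$. The sums over $t$ telescope. Since $g$ depends only on coordinates below $N$, $p^{s,m_s}$ can be replaced by $p^{s,s^2}$. The result is
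$$
\Lambda g^*-\Lambda g\le C\Sigma\Big(1+2\sum_sw_s\Big)-C_1\sum_s\delta(s)[U^+(s)+U^-(s)].
$$
As $\sum_sw_s\le1$, Lemma 2.2 gives a constant $C_1$ for which
$$
\Lambda g^*\le\Lambda g.\tag{2.7}
$$

With $S_k=X_1+\cdots+X_k$, now take
$$
g_k(y)=f(Y_1,\ldots,Y_k,S_k+y_0,\ldots,S_k+y_{N-k-1}).
$$
By (2.7), applied conditionally, $\Lambda g_k$ is a supermartingale. Hence
$$
Ef(Y_1,\ldots,Y_N)=E\Lambda g_N\le\Lambda g_0\le v(1)+\mathcal E,
$$
where the last step uses $\eta\le\mathbf e$ and $s\eta+p^{s,t}\le3s\mathbf e$. Reversing all signs gives the lower bound. ∎

## 3. An approximation for $Ef(S)$

Theorem 2.4 requires increments that are nearly distributed as $Z$. They will be obtained by grouping the walk into blocks. The first lemma takes care of fluctuations within blocks.

**Lemma 3.1.** *For every $B$ there are constants $\theta_0>0$ and $C$, depending on $B$, $d$ and $\mathbf e$, such that the following holds. Let $\alpha$ be regular, and let $\Xi$ and $\Xi'$ be continuous adapted processes on $[0,N]$ starting at zero. Assume that, conditionally on the past at time $k-1$,*
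$$
X=\Xi(k)-\Xi(k-1)\quad\text{and}\quad M=\sup_{k-1\le t\le k}|\Xi(t)-\Xi(k-1)|
$$
*satisfy*
$$
\sup_{\phi\in\mathcal S_r}|E\phi(X)-E\phi(Z)|\le\alpha(r),\qquad P(M>r)+P(|Z|>r)\le B[\alpha(r)+r^{-5}]\tag{3.1}
$$
*for all $r>0$ and $1\le k\le N$, and assume the same for $\Xi'$. Suppose that, for some $R\in[0,\infty]$,*
$$
\sum_{r\le R}r\min\{r^2,N\}\alpha(r)\le\theta_0,\tag{3.2}
$$
*and put $\Theta=\sum_{r>R}r^2\alpha(r)$. Then, for increasing Borel $f$ with $0\le f\le1$,*
$$
|Ef(\Xi)-Ef(\Xi')|\le C(Q+\Theta),\qquad Q=\sup_xE[f(\Xi'+(x+1)\mathbf e)-f(\Xi'+x\mathbf e)].
$$

*Proof.* For a positive integer $\ell$, let $D=2M\mathbf e\,I\{M>\ell\}$. Both $(X,D)$ and $(X,-D)$ satisfy (A1)–(A3) with the regular function
$$
\delta(r)=C_2[\ell^4\alpha(r)+\ell^{-1}r^{-4}],
$$
where $C_2$ does not depend on $\ell$. Indeed, (A1) is part of (3.1). In (A2), the difference is at most $\alpha(1)\le\ell^4\alpha(r)$ if $r\le\ell$. If $r>\ell$, it is at most $P(M>r/2)+P(|Z|>r/2)$, and (3.1) applies. Finally, the event in (A3) implies $M>\max\{\ell,cr\}$, and (3.1) applies again.

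Write $w_s=w_s'+w_s''$, where $w_s''$ is the contribution of $\alpha(s)$ for $s>R$. Choosing first $\ell$ and then $\theta_0$, we can arrange that
$$
\sum_ssw'_s\le C_1C_2(\ell^4\theta_0+2/\ell)\le1/24 .
$$
Also $\sum_sw_s''\le C\Theta$. This can be assumed to be at most $1/2$, since otherwise the lemma is trivial. So $\sum_sw_s\le1$.

For $y\in(\mathbb R^d)^N$, let $\hat f(y)$ be the supremum of $f(x)$ over continuous paths $x$ such that, for some $\theta>0$,
$$
x(t)\le y_k-\theta\mathbf e,\qquad k-1\le t\le k,\quad1\le k\le N .
$$
This function is increasing and lower semicontinuous. If $x(t)\le y_k$ on each block $[k-1,k]$, then $f(x)\le\hat f(y+\mathbf e)$. If $x(t)\ge y_k$ on each block, then $f(x)\ge\hat f(y)$. On the $k$th block,
$$
\Xi(k)-D_k-2\ell\mathbf e\le\Xi(t)\le\Xi(k)+D_k+2\ell\mathbf e .
$$

Define $v$ from $\hat f$ as in Theorem 2.4, and put $\bar v=\sup_x[v(x+1)-v(x)]$ and $\ell'=2\ell+2$. Then $v(x+3s)-v(x-3s)\le\min\{6s\bar v,1\}$. Applying Theorem 2.4 to translates of $\hat f$ gives
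$$
v(x-\ell')-\bar v/4-C\Theta\le Ef(\Xi+x\mathbf e)\le v(x+\ell')+\bar v/4+C\Theta\tag{3.3}
$$
for all real $x$, and the same bounds hold for $\Xi'$. The bounds for $\Xi'$ at $x+1+\ell'$ and $x-\ell'$ show that
$$
v(x+1)-v(x)\le(2\ell'+1)Q+\bar v/2+C\Theta .
$$
Thus $\bar v\le C(Q+\Theta)$. By (3.3) with $x=0$, $Ef(\Xi)$ and $Ef(\Xi')$ lie in a common interval of length at most $C(\bar v+\Theta)$. ∎

The next result is a martingale form of Theorem 1.1. In $\mathbb R^d$, $Q_f$ is defined using shifts in the direction $\mathbf e$.

**Theorem 3.2.** *Let $X_k$ be martingale differences in $\mathbb R^d$ with conditional covariance the identity. Let $\varepsilon$ be a regular function such that their conditional distributions almost surely satisfy*
$$
\sup_{\phi\in\mathcal S_r}\big|E[\phi(X_k)\mid\mathcal F_{k-1}]-E\phi(\xi)\big|\le\varepsilon(r),\qquad r>0,
$$
*and put $\Gamma_n=1+\int_0^{\sqrt n}r^2\varepsilon(r)\,dr$, assumed finite. Let $f$ be an increasing Borel functional.*

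*(a) If $f$ depends on the path on $[0,n]$, and $E|f(W)|$ and $Q_f(\Gamma_n)$ are finite, then*
$$
|Ef(S)-Ef(W)|\le CQ_f(\Gamma_n).
$$

*(b) If $0\le f\le1$ and $f$ depends on the path on $[0,n']$ for any finite $n'$, then*
$$
|Ef(S)-Ef(W)|\le CQ_f(\Gamma_n)+C\int_{\sqrt n}^\infty r\varepsilon(r)\,dr .
$$

*Proof.* Let $m=\lceil C_3\Gamma_n\rceil^2$, with $C_3$ to be chosen. We use Lemma 3.1 with $Z=\xi$,
$$
\Xi(t)=S(mt)/\sqrt m,\qquad\Xi'(t)=W(mt)/\sqrt m .
$$
For (a), first replace $X_k$, $k>n$, by independent standard normal vectors, and take
$$
N=\lceil n/m\rceil,\qquad\alpha(r)=\min\{m,n\}\varepsilon(r\sqrt m),\qquad R=\infty .
$$
For (b), take
$$
N=\lceil n'/m\rceil,\qquad\alpha(r)=m\varepsilon(r\sqrt m),\qquad R=\sqrt{n/m}.
$$

If $\phi\in\mathcal S_r$, then translates of $\phi(\cdot/\sqrt m)$ and their averages lie in $\mathcal S_{r\sqrt m}$. The first bound in (3.1) follows by replacing the increments of a block with normal ones, starting from the last. For the second bound, a smooth cutoff gives
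$$
P(|X|>r/2)\le P(|Z|>r/4)+C\alpha(r).
$$
Chebyshev's inequality, applied conditionally at the first time a partial sum of the block exceeds $r$ in length, gives $P(M>r)\le2P(|X|>r/2)$ when $r^2\ge16d$. So (3.1) holds for $\Xi$, with $B$ depending only on $d$. It clearly holds for $\Xi'$.

In case (a), $N\min\{m,n\}\le2n$. By regularity, the sum in (3.2) is at most
$$
\frac C{\sqrt m}\int_0^\infty\min\{r^2,n\}\varepsilon(r)\,dr\le\frac{C\Gamma_n}{\sqrt m},
$$
where we used
$$
n\int_{\sqrt n}^\infty\varepsilon(r)\,dr\le n^{3/2}\varepsilon(\sqrt n)\le\Gamma_n .
$$
In case (b), the sum is again at most $C\Gamma_n/\sqrt m$, and $\Theta\le C\int_{\sqrt n}^\infty r\varepsilon(r)\,dr$. Thus (3.2) holds if $C_3$ is large enough. Since $Q_f$ is nondecreasing and subadditive, $Q=Q_f(\sqrt m)\le CQ_f(\Gamma_n)$.

This proves (b), and by scaling it proves (a) for bounded $f$. Truncating $f$ does not increase $Q_f$. Monotone convergence for the positive and negative parts then shows that $f(S)$ is integrable, and (a) follows in general. ∎

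For i.i.d. real increments, $\varepsilon$ can be read off from the characteristic function. Let $\mathcal T$ denote the $C^4$ functions, in any dimension, with
$$
|\nabla^j\phi(y)|\le1+|y|,\qquad1\le j\le4 .
$$

**Lemma 3.3.** *If $X$ is real with $EX=0$ and $EX^2=1$, and $\phi\in\mathcal T$, then*
$$
|E\phi(tX)-E\phi(t\xi)|\le C\big[|q(t)|+\min\{t^2,t^4\}\big].
$$

*Proof.* Uniformly in $y$,
$$
\phi(y)=\phi(0)+\phi'(0)y+\tfrac12\phi''(0)y^2+\phi'''(0)(y-\sin y)+O(\min\{y^2,y^4\}),
$$
and $\min\{y^2,y^4\}\le C(\cos y-1+y^2/2)$. The quadratic part has the same mean at $tX$ and $t\xi$. The other terms have mean $O(\min\{t^2,t^4\})$ at $t\xi$, while
$$
E(tX-\sin tX)=-\operatorname{Im}q(t),\qquad E(\cos tX-1+t^2X^2/2)=\operatorname{Re}q(t).\qquad∎
$$

*Proof of Theorem 1.1.* Take $\varepsilon(r)=\sup_{\phi\in\mathcal S_r}|E\phi(X)-E\phi(\xi)|$. This is regular, because $B^2\mathcal S_{Br}\subset\mathcal S_r\subset B^4\mathcal S_{Br}$ for $B\ge1$. If $\phi\in\mathcal S_r$, then $y\mapsto\phi(ry)-r\phi'(0)y$ lies in $\mathcal T$. Also, $\cos(x/r)$ and $\sin(x/r)$ lie in $\mathcal S_r$. Hence
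$$
\varepsilon(r)\le C\big[|q(1/r)|+\min\{r^{-2},r^{-4}\}\big],\qquad|q(1/r)|\le2\varepsilon(r)+\min\{r^{-2},r^{-4}\}.\tag{3.4}
$$
Now $\gamma_n=\int_0^{\sqrt n}r^2|q(1/r)|\,dr$, and $\gamma_n\ge\int_2^\infty(t^2/2-2)t^{-4}\,dt=1/6$. So
$$
c\gamma_n\le\Gamma_n\le C\gamma_n,\tag{3.5}
$$
and the result follows from Theorem 3.2(a). ∎

*Proof of the upper bound in Theorem 1.2.* Let $n<\infty$, and on $\mathcal C[0,n]$ define
$$
\varrho(x,y)=\sup_t\,[x(t)-y(t)]_+ .
$$
Since $S(0)=W(0)$, $\Delta_n=\inf E\varrho(S,W)$. The cost $\varrho$ is nonnegative and continuous. By Kantorovich duality (Villani [16], Theorem 5.10), the infimum is attained and equals the supremum of $E\phi(S)-E\psi(W)$ over bounded continuous $\phi,\psi$ with $\phi(x)-\psi(y)\le\varrho(x,y)$.

For such a pair, put $f(x)=\inf_y[\psi(y)+\varrho(x,y)]$. Then $\phi\le f\le\psi$, and the triangle inequality for $\varrho$ gives $f(x)-f(x')\le\varrho(x,x')$. So $f$ is continuous and increasing, and $Q_f(h)\le h$. By Theorem 1.1,
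$$
E\phi(S)-E\psi(W)\le Ef(S)-Ef(W)\le C\gamma_n .
$$

For $n=\infty$, extend the optimal couplings for finite $n$ to $[0,\infty)$. They have fixed marginals, so they form a tight family. Under any weak limit point, $E\sup_{t\le k}[S(t)-W(t)]\le C\gamma_\infty$ for each $k$, and we can let $k\to\infty$. ∎

*Proof of the upper bounds in Theorem 1.3.* Suppose first that $f=I_A$ depends only on the path on $[n,n']$. On this interval a shift by $h\mathbf e$ agrees with a shift by $h\mathbf e\min\{t/n,1\}$. The latter changes the law of $W$ by at most $h|\mathbf e|/\sqrt n$ in total variation. So $Q_f(h)\le Ch/\sqrt n$.

By Taylor expansion we can take $\varepsilon(r)=C\min\{r^{-2},\beta r^{-3}\}$. Then
$$
\Gamma_n\le C\beta\log(n+1),\qquad\int_{\sqrt n}^\infty r\varepsilon(r)\,dr\le C\beta/\sqrt n,
$$
and Theorem 3.2(b) gives (1.2). In the symmetric i.i.d. case, use instead the smaller $\varepsilon$ in (3.4), for which $\Gamma_n\le C\gamma_\infty\le C\beta$.

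For general $A$, let $H\subset A$ be compact for locally uniform convergence. The sets
$$
A_{n'}=\{x:\ x\ge y\text{ on }[n,n']\text{ for some }y\in H\}
$$
are closed and increasing. By compactness, they decrease as $n'\to\infty$ to a set between $H$ and $A$. So $P(S\in H)-P(W\in A)$ and $P(W\in H)-P(S\in A)$ both satisfy the stated upper bound. Inner regularity completes the argument. ∎

*Proof of Theorem 1.4.* The first three moments of $X$ and $L(1)$ agree, and $EL(1)^4=3+2\kappa^2\le5EX^4$. So
$$
|E\phi(X)-E\phi(L(1))|\le EX^4/r^4,\qquad\phi\in\mathcal S_r .
$$
Let $m=\lceil C_4EX^4\rceil$, with $C_4\ge1$, and take
$$
\Xi(t)=\frac{S(mt)}{\sqrt{m/2}},\qquad\Xi'(t)=\frac{L(mt)}{\sqrt{m/2}},\qquad Z=\Xi'(1).
$$
Then $Z$ has the form $\xi+J$ with $EJ^2=1$. Here $J$ is normal, or is a centered Poisson variable scaled to have jumps of size at most $\sqrt8$. In both cases $EZ^6\le C$.

As in the proof of Theorem 3.2, (3.1) holds with an absolute $B$ and $\alpha(r)=4r^{-4}/C_4$. If $C_4$ is large, (3.2) holds with $R=\infty$ for every $N$. When $A$ depends only on $[n,n']$, shifting the Gaussian part of $L$ shows that $Q\le C\sqrt{m/n}$, and Lemma 3.1 gives the result. General $A$ are handled by compact approximation as before. ∎

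## 4. A lower bound for $\Delta_n$

In this section the increments are i.i.d. and real.

**Theorem 4.1.** *For every $n\ge2$ there is an increasing functional $F$ on $\mathcal C[0,n]$, with $F(x+y)=F(x)+y$ for constants $y$, such that*
$$
EF(S)-EF(W)\ge c\gamma_n-C .
$$

The functional will collect the discrepancy between the characteristic functions at a geometric sequence of scales. Let $b\ge2$ be an integer, to be chosen large. Until it is fixed, constants do not depend on $b$. Put
$$
r_j=b^j,\qquad n_0=0,\qquad n_j=2n_{j-1}+r_j^2,
$$
so that $n_j\le2r_j^2$. Define $F_j$ on $\mathcal C[0,n_j]$ by $F_0(x)=x(0)$ and
$$
F_j(x)=\frac{F'+F''}2+\frac{r_j}2\cos\Big(\frac{F''-F'}{r_j}-\vartheta_j\Big),
$$
where $F'=F_{j-1}(x)$ and $F''=F_{j-1}(x(n_{j-1}+r_j^2+\cdot))$. The phases $\vartheta_j$ are specified below. The right side is nondecreasing in $F'$ and $F''$, so $F_j$ is increasing. It also commutes with constant shifts.

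Define centered vectors
$$
V_j=r_j^{-1}\big(F_j(S)-EF_j(S),\ F_j(S)-S(n_j)-EF_j(S)\big).
$$
Let $V'$ and $V''$ be the copies of $V_{j-1}$ from the first and last $n_{j-1}$ increments. Let $r_jU$ be the sum of the $r_j^2$ increments between them. These three variables are independent. With $T_j=U+(V''_1-V'_2)/b$, we have
$$
V_j=\Big(\frac{V_1'}b+\frac{T_j}2,\ \frac{V_2''}b-\frac{T_j}2\Big)+\Big[\frac12\cos(T_j-\vartheta_j)-\nu_j\Big](1,1),\tag{4.1}
$$
where
$$
\nu_j=\tfrac12E\cos(T_j-\vartheta_j)=[EF_j(S)-EF_{j-1}(S)]/r_j .
$$

Tildes will denote the same quantities with $W$ in place of $S$. Recursively choose $\vartheta_j$ to be an argument of $E\exp(\mathrm iT_j)-E\exp(\mathrm i\tilde T_j)$. Then
$$
\mu_k:=EF_k(S)-EF_k(W)=\frac12\sum_{j=1}^kr_j\big|E\exp(\mathrm iT_j)-E\exp(\mathrm i\tilde T_j)\big|.\tag{4.2}
$$
To show that discrepancies from smaller scales have little effect on each summand, define
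$$
\sigma_j=\sup_{\phi\in\mathcal T}|E\phi(V_j)-E\phi(\tilde V_j)|,\qquad a_j=r_j^2|q(1/r_j)|+r_j^{-2}.
$$
Note that $\sigma_0=0$.

**Lemma 4.2.** *If $b$ is large enough, then $E|V_j|^2+E|\tilde V_j|^2\le C$, and for $j\ge1$,*
$$
|E\psi(V_{j-1}/b)-E\psi(\tilde V_{j-1}/b)|\le Cb^{-2}\sigma_{j-1},\qquad\psi\in\mathcal T,\tag{4.3}
$$
$$
r_j\sigma_j\le Cr_ja_j+Cb^{-1}r_{j-1}\sigma_{j-1}.\tag{4.4}
$$

*Proof.* By (4.1), $\|V_j\|_2\le C+Cb^{-1}\|V_{j-1}\|_2$, and similarly for $\tilde V_j$. This gives the moment bound.

If $\psi\in\mathcal T$, then $|\nabla\psi(y)-\nabla\psi(0)|\le C|y|$. This follows from the bound for $\nabla^2\psi$ when $|y|\le1$, and from the bound for $\nabla\psi$ otherwise. So
$$
y\mapsto\psi(y/b)-\nabla\psi(0)\cdot y/b
$$
lies in $Cb^{-2}\mathcal T$. Since $V_{j-1}$ and $\tilde V_{j-1}$ have mean zero, (4.3) follows.

Next, for $\psi\in\mathcal T$ on the line,
$$
|E\psi(U)-E\psi(\tilde U)|\le Ca_j.\tag{4.5}
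$$
To see this, replace the $r_j^2$ summands of $U$ one at a time. At each step apply Lemma 3.3, with $t=1/r_j$, to $\psi(x+\cdot)/(1+|x|)$. Here $x$ is the sum of the other summands, and $E|x|\le1$.

Write (4.1) as $V_j=\Phi(V'/b,V''/b,U)-\nu_j(1,1)$. The map $\Phi$ has $|\Phi(0)|\le1$ and bounded derivatives of orders one to four, and $|\nu_j|\le1/2$. For $\phi\in\mathcal T$, integrating $\phi(\Phi-\nu_j(1,1))$ over any two of its three arguments, with or without tildes, therefore gives a function in $C\mathcal T$ of the third. Using (4.3) twice and (4.5) once,
$$
\big|E\phi(V_j)-E\phi\big(\tilde V_j+(\tilde\nu_j-\nu_j)(1,1)\big)\big|\le C(a_j+b^{-2}\sigma_{j-1}).
$$
The choice $\phi(y)=y_1$ gives the same bound for $|\tilde\nu_j-\nu_j|$. Removing this shift changes the second expectation by at most $C|\tilde\nu_j-\nu_j|$. So $\sigma_j\le C(a_j+b^{-2}\sigma_{j-1})$, which is (4.4). ∎

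*Proof of Theorem 4.1.* Let $z_j=r_j^2q(1/r_j)$, so that $|z_j|\le1$. Expanding the logarithm of the characteristic function,
$$
E\exp(\mathrm iU)=\exp\{-1/2+z_j+O(r_j^{-2})\}.
$$
Since $|\exp(z)-1|\ge|z|/4$ for $|z|\le1$,
$$
|E\exp(\mathrm iU)-E\exp(\mathrm i\tilde U)|\ge ca_j-Cr_j^{-2}.
$$
By independence,
$$
E\exp(\mathrm iT_j)=E\exp(\mathrm iU)\,E\exp\{\mathrm i(V_1''-V_2')/b\}.
$$
For large $b$, the last factor has modulus at least $1/2$, by the moment bound. By (4.3), it differs from its Brownian counterpart by at most $Cb^{-2}\sigma_{j-1}$. So (4.2) gives
$$
\mu_k\ge c\sum_{j=1}^kr_ja_j-C-\frac Cb\sum_{j=1}^kr_j\sigma_j .
$$
For large $b$, summing (4.4) shows that $\sum_{j=1}^kr_j\sigma_j\le C\sum_{j=1}^kr_ja_j$. We can therefore fix an absolute $b$, large enough that the factor $Cb^{-1}$ in (4.4) is at most $1/2$, for which
$$
\mu_k\ge c\sum_{j=1}^kr_ja_j-C,\qquad k\ge0 .
$$

Let $k$ be the largest integer with $2r_k^2\le n$, and take $F=F_k$. Since $r^2\varepsilon(r)$ is nonincreasing and $\sqrt n<\sqrt2\,br_k$, (3.4) and (3.5) give
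$$
\gamma_n\le C+C\sum_{j=0}^kr_j^3\varepsilon(r_j)\le C+C\sum_{j=1}^kr_ja_j .
$$
Hence $\mu_k\ge c\gamma_n-C$. ∎

*Proof of the lower bound in Theorem 1.2.* Under any coupling, $F(S)-F(W)\le\sup_{t\le n}[S(t)-W(t)]$. So $\Delta_n\ge c\gamma_n-C$ for $n\ge2$. This also holds for $n=1$, because $\gamma_1\le1$.

It remains to bound $\Delta_n$ away from zero. Since $S(t)-W(t)$ has mean zero, an optimal coupling has $E|S(t)-W(t)|\le2\Delta_n$ for $t\le1$. But $2S(1/2)=S(1)$, and so
$$
\sqrt{2/\pi}=E|2W(1/2)-W(1)|\le6\Delta_n .
$$
The two bounds together give $\Delta_n\ge c\gamma_n$. The case $n=\infty$ follows from $\Delta_\infty\ge\Delta_n$. ∎

*Proof of the lower bound in Theorem 1.3.* Suppose $E|X|^3<\infty$ and $EX^3\ne0$, and let constants now depend on the distribution of $X$. The terms $r_ja_j$ are bounded, so $r_j\sigma_j$ is bounded by (4.4). With $k$ as above, $\sigma_k=O(1/\sqrt n)$.

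Define $F^*(x)=F_k(x(n+\cdot))$, an increasing functional on $\mathcal C[n,\infty)$. Then $F^*(S)$ has the distribution of
$$
S_n+r_kV_{k,1}+EF_k(S),
$$
with the first two terms independent. Let $\Psi$ be the standard normal distribution function. Replacing $S_n$ by $W(n)$ as in (4.5), and then $V_k$ by $\tilde V_k$,
$$
E\Psi\Big(\frac{F^*(S)}{\sqrt n}\Big)=E\Psi\Big(\frac{F^*(W)+\mu_k}{\sqrt n}\Big)+O(1/\sqrt n).
$$
Since $|\nu_j|$ and $|\tilde\nu_j|$ are at most $1/2$, both $EF_k(W)$ and $\mu_k$ are $O(\sqrt n)$. So $F^*(W)/\sqrt n$ has bounded second moment. As $\Psi'$ is bounded below on compact sets, Theorem 4.1 and (1.1) give
$$
E\Psi\Big(\frac{F^*(S)}{\sqrt n}\Big)-E\Psi\Big(\frac{F^*(W)}{\sqrt n}\Big)\ge\frac{c\mu_k-C}{\sqrt n}\ge\frac{c\log n}{\sqrt n}
$$
for large $n$. The left side is an average over $y$ of $P(S\in A_y)-P(W\in A_y)$, where $A_y=\{F^*>y\sqrt n\}$. One of these increasing events therefore has error at least $c\log n/\sqrt n$. ∎

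## References

[1] Bártfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess gehörenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. *Studia Sci. Math. Hungar.* **1** 161–168.

[2] Bolthausen, E. (1982). Exact convergence rates in some martingale central limit theorems. *Ann. Probab.* **10** 672–688.

[3] Borovkov, A.A. (1973). On the rate of convergence for the invariance principle. *Theory Probab. Appl.* **18** 207–225.

[4] Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

[5] Denisov, D., Tarasov, A. and Wachtel, V. (2026). Corrected diffusion approximation for random walks conditioned to stay positive. arXiv:2602.18120.

[6] El Machkouri, M. and Ouchti, L. (2007). Exact convergence rates in the central limit theorem for a class of martingales. *Bernoulli* **13** 981–999.

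[7] Keener, R. (2013). Improving Brownian approximations for boundary crossing problems. *Bernoulli* **19** 137–153.

[8] Komlós, J., Major, P. and Tusnády, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF. I, II. *Z. Wahrsch. Verw. Gebiete* **32** 111–131; **34** 33–58.

[9] Lindeberg, J.W. (1922). Eine neue Herleitung des Exponentialgesetzes in der Wahrscheinlichkeitsrechnung. *Math. Z.* **15** 211–225.

[10] Lopes, M.E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

[11] Major, P. (1976). The approximation of partial sums of independent RV's. *Z. Wahrsch. Verw. Gebiete* **35** 213–220.

[12] Nagaev, S.V. (1970). On the speed of convergence in a boundary problem. I, II. *Theory Probab. Appl.* **15** 163–186, 403–429.

[13] Sakhanenko, A.I. (1974). On the speed of convergence in a boundary problem. *Theory Probab. Appl.* **19** 399–403.

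[14] Siegmund, D. (1979). Corrected diffusion approximations in certain random walk problems. *Adv. in Appl. Probab.* **11** 701–719.

[15] Siegmund, D. and Yuh, Y.-S. (1982). Brownian approximations to first passage probabilities. *Z. Wahrsch. Verw. Gebiete* **59** 239–248.

[16] Villani, C. (2009). *Optimal Transport: Old and New*. Berlin: Springer.
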